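\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Rem}[Def]{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\pf}{\noindent{\it Proof\/}: }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}
\title{The Spin Gap of Heisenberg Antiferromagnets\\ with an Easy Axis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spin-$S$ XXZ antiferromagnet on $\bZ^d$ with anisotropy $\Delta>1$, in two cases: (i) $d\ge3$ and $S$ arbitrary; (ii) $d=2$ and $S\ge1$. In both we prove, for \emph{every} $\Delta>1$, that a total magnetization $q$ costs an energy of at least $h_0|q|$, with $h_0>0$ independent of the volume. So there is a spin gap, the magnetization curve has a plateau at zero, and transverse correlations decay exponentially. Earlier proofs in $d\ge2$ needed $\Delta$ large. The threshold $\Delta=1$ is sharp. In particular, the half-filled hard-core Bose gas in $d\ge3$ changes from a condensate to an incompressible insulator exactly where the nearest-neighbour repulsion equals twice the hopping. For $d=2$ and $S=\frac12$ our proof covers $\Delta\ge1.8$. The method is reflection positivity, combined with a percolation argument for random loops.
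\end{abstract}

\section{Introduction}

Our subject is the quantum Hamiltonian
\begin{equation}\label{H}
H=\sum_{\langle xy\rangle}\bigl(S^1_xS^1_y+S^2_xS^2_y+\Delta\,S^3_xS^3_y\bigr)
\end{equation}
for spins of size $S\in\{\frac12,1,\frac32,\dots\}$ on the torus $\Lambda=(\bZ/L\bZ)^d$. Here $d\ge2$, $L\ge4$ is even, and the sum is over nearest-neighbour edges. We put $N=L^d$ and write $E_0$ for the lowest eigenvalue. Three features of $H$ will be used:
\begin{enumerate}
\item[i)] the magnetization $Q=\sum_xS^3_x$ commutes with $H$;
\item[ii)] the model is reflection positive, both in space and in imaginary time;
\item[iii)] the third axis is an easy axis, i.e., $\Delta>1$.
\end{enumerate}

Spin-wave theory \cite{An,Ku} predicts that an easy axis, however weak, makes the magnons massive. The corresponding statement about $H$ is that
\begin{equation}\label{gap}
H-E_0\ \ge\ h_0\,|Q|
\end{equation}
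for some $h_0>0$ which does not depend on $L$. For the chain, the spin gap is known from the Bethe ansatz \cite{dCG,YY}. For $d\ge2$ it is seen numerically \cite{KoT,BS}, but to our knowledge it has been proved only for large $\Delta$, by expansions about the Ising model.

We prove (\ref{gap}), for all multiples $L$ of a fixed integer (Theorem \ref{main}), whenever $\Delta>1$ and
\begin{equation}\label{cond}
2S^2\Delta^2>(\Delta+2)\,I_d^2 .
\end{equation}
Here
\[
I_d=\int_{[-\pi,\pi]^d}\varphi_+\sqrt{\frac{1+\varphi}{1-\varphi}}\;\frac{dk}{(2\pi)^d},
\qquad \varphi(k)=\frac1d\sum_{i=1}^d\cos k_i ,
\]
and $\varphi_+=\max(\varphi,0)$. \emph{Condition (\ref{cond}) holds for all $\Delta>1$, unless $d=2$ and $S=\frac12$.} In that one case it holds for $\Delta\ge1.8$, and we leave the rest of that case open. In all other cases the result is sharp: for $0\le\Delta\le1$ there is transverse long-range order \cite{KLS1,KLS2,KK}, and such order forces the spin gap to close \cite{KT}.

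A classical example shows what to expect. Replace the spins by vectors of length $S$. The N\'eel configuration along the easy axis has energy $-d\Delta S^2$ per site. To produce a magnetization $\mu$ per site, lay the two sublattices in the plane and tilt them upward. The extra energy per site is
\[
d\bigl((\Delta-1)S^2+(\Delta+1)\mu^2\bigr)\ \ge\ 2dS\sqrt{\Delta^2-1}\;|\mu| .
\]
For quantum spins and $\Delta$ near $1$, the zero-point energy is much larger than this difference. No reference state is then known about which one could expand.

We therefore work with the Euclidean picture, in which the spins are colours carried by random loops in space-time. Reflection positivity shows that large blocks have a definite majority colour (Sections \ref{Sbasic} and \ref{Schess}). This does not suffice, for a single thin loop can carry a unit of $Q$ without affecting any block average. The main new step, in Section \ref{Sloops}, shows that a long loop takes the colour of its surroundings as soon as $\Delta>1$. In Section \ref{Sgap} we conclude that $Q\ne0$ requires a chain of rare defects running around the whole time circle.

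The infrared method on which we build is that of \cite{DLS,NP,KLS1,KLS2}. It was applied to (\ref{H}) by Kubo and Kishi \cite{KK}, who obtained long-range order in essentially the range (\ref{cond}). Chessboard estimates for anisotropic quantum magnets go back to Fr\"ohlich and Lieb \cite{FL}, and the loops to Aizenman and Nachtergaele \cite{AN}. For large $\Delta$ see \cite{BKU,DFF,Ya}. The closest non-perturbative results assume an external field which breaks the symmetry between the sublattices. With a strong such field, a charge gap is derived from the suppression of winding loops in \cite{ALSSY}. With any nonzero one, a gap follows from Lee--Yang theory \cite{RT}, but that bound vanishes with the field.

\section{Preliminaries}

From now on $\Delta>1$ and (\ref{cond}) are assumed. We write $\varepsilon_x=(-1)^{x_1+\dots+x_d}$, $s_x=\varepsilon_xS^3_x$ and $D=d+1$. The Euclidean product and norm on $\bR^\Lambda$ are $(\cdot,\cdot)$ and $|\cdot|$. A real even function of the momentum $k$ is identified with the corresponding convolution on $\bR^\Lambda$. Thus the graph Laplacian is $\ell=2d(1-\varphi)$, and $4|k|^2/\pi^2\le\ell(k)\le|k|^2$. The letters $c,C$ denote positive constants depending only on $d,S,\Delta$.

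\begin{Rem}{\rm The values $I_2<0.65$ and $I_3<0.36$ are known from \cite{KLS2,KK}. As observed in \cite{KLS2}, the integrand of $I_d$ is convex in $\varphi$, so $I_d$ decreases with $d$ by Jensen's inequality. Since $\Delta^2/(\Delta+2)$ is increasing, (\ref{cond}) holds for all $\Delta>1$ if $2S^2>3I_d^2$. This covers $d\ge3$, and $d=2$ with $S\ge1$. For $d=2$, $S=\frac12$ and $\Delta=1.8$, we have $1.62>3.8\cdot0.65^2$.}
\end{Rem}

We split each spin into $2S$ spins of size $\frac12$. Let $V=\Lambda\times\{1,\dots,2S\}$, and join $u,v\in V$ by an edge if the underlying sites are neighbours. Put $\varepsilon_u=\varepsilon_x$ for $u$ over $x$. On $\mathbf H=(\mathbb C^2)^{\otimes V}$ let $T^i_u$ be the spin-$\frac12$ operators, let $S^i_x$ be their sum over the vertices above $x$, and define $H$ and $Q$ as before. The original model is the restriction to the vectors that are symmetric above each site.

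Label the product basis of $\mathbf H$ by $\tau_u=2\varepsilon_uT^3_u\in\{\pm1\}$. Fix its phases by rotating the odd sites through $\pi$ about the third axis. Up to an additive constant,
\begin{equation}\label{XY}
-H=\sum_{uv}\bigl(\tfrac12X_{uv}+\lambda Y_{uv}\bigr),\qquad\lambda=\tfrac12(\Delta-1)>0,
\end{equation}
where $X=\sum_{a,a'=\pm}|aa\rangle\langle a'a'|$ and $Y=\sum_{a=\pm}|aa\rangle\langle aa|$.

\begin{Lemma}\label{split}
It suffices to prove {\rm(\ref{gap})} on $\mathbf H$.
\end{Lemma}

\pf By (\ref{XY}) and the Perron--Frobenius theorem, $H$ has a ground state in $\mathbf H$ with nonnegative coefficients. Its symmetrization above each site is a nonzero ground state. So both models have the same $E_0$.\eop

We work on $\mathbf H$ until Theorem \ref{main} is proved. The following is the ground-state form of Gaussian domination \cite{DLS,KLS1}.

\begin{Thm}[Dyson--Lieb--Simon]\label{GD}
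If $f\in\bR^\Lambda$ and $\sum_xf_x=0$, then
\[H-E_0\ \ge\ (f,s)-\frac1{2\Delta}(f,\ell^{-1}f).\]
\end{Thm}

The proof does not need the spins to be irreducible. It uses only that, after the odd sites are rotated through $\pi$ about the second axis, the interaction is $-(S^1\otimes S^1+iS^2\otimes iS^2+\Delta S^3\otimes S^3)$, with all three matrices real.

Next we recall the loop representation \cite{AN,Ue}. Fix $\beta>0$. Above each edge $uv$ put two Poisson processes on $\bR/\beta\bZ$: \emph{bars} of rate $\frac12$ and \emph{marks} of rate $\lambda$. All these processes are independent. At a bar on $uv$ at time $t$, cut the time circles of $u$ and $v$, then join $(u,t-)$ to $(v,t-)$ and $(u,t+)$ to $(v,t+)$. This divides $V\times\bR/\beta\bZ$ into \emph{loops}, which depend on the bars alone. A \emph{colouring} $\tau$ assigns a sign to each loop. It is \emph{compatible} with a mark on $uv$ at time $t$ if $\tau(u,t)=\tau(v,t)$.

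\begin{Def}{\rm The measure $\bP$ on bars, marks and colourings is the Poisson law times the counting measure on compatible colourings, normalized to have mass one.}
\end{Def}

Expanding $e^{-\beta H}$ by means of (\ref{XY}) shows that $t\mapsto\tau(\cdot,t)$ is the imaginary-time process of $H$. That is, expectations of products of diagonal operators at given times are the time-ordered traces, divided by $\Tr e^{-\beta H}$. In particular, if $W$ is diagonal and $W\le H-E_0$, then
\begin{equation}\label{FK}
\bE\exp\int_0^\beta W(t)\,dt=\frac{\Tr e^{-\beta(H-W)}}{\Tr e^{-\beta H}}\le\dim\mathbf H .
\end{equation}

\begin{Lemma}\label{props}
The following hold:
\begin{enumerate}
\item[\rm1)] The law of $\tau$ is invariant under translations and under $\tau\mapsto-\tau$. It is reflection positive for planes of constant time and for coordinate planes bisecting edges.
\item[\rm2)] All correlation functions of the process of bars are at most $1$.
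\end{enumerate}
\end{Lemma}

\pf (1) Invariance is clear from the definition. For a time reflection, condition on $\tau$ at the two fixed times. For a space reflection, condition on the bars and marks that cross the two planes, and on the colours just before and just after them. In both cases the two halves become independent, and their laws are mirror images.

(2) Call \emph{clusters} the classes of loops connected by marks. Bars and marks have density proportional to $2^{\#\text{clusters}}$ with respect to the Poisson law. Adding a bar replaces one pairing of four ends by another, which changes the number of clusters by at most one. By the Mecke formula, the $n$-point function is at most $(2\cdot\frac12)^n$.\eop

\section{A Basic Lemma}\label{Sbasic}

The usual infrared bound concerns the ground state. We need order in every state of small energy density. (Estimates of this kind for the isotropic model appear in \cite{MS}.) We obtain it by measuring the $s_x$ weakly and using the outcome as the field in Theorem \ref{GD}. The sum rule that follows is the one of \cite{KLS2,KK}.

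Put $u_0=\Delta S^2/(\Delta+2)$. By (\ref{cond}) we may define $m>0$ by
\[6m^2=u_0-I_d\sqrt{u_0/(2\Delta)} .\]
For a cube $b\subset\Lambda$, let $M_b$ be the average of $s_x$ over $b$.

\begin{Lemma}\label{basic}
There is $c>0$ with the following property. Let $\rho$ be a positive integer, let $L$ be a sufficiently large multiple of $\rho$, and tile $\Lambda$ by cubes $b$ of side $\rho$. Then
\begin{equation}\label{order}
H-E_0\ \ge\ c\,\rho^{d-2}\sum_b\,(3m^2-M_b^2).
\end{equation}
\end{Lemma}

\pf Let $\psi$ be a unit vector, with expectation $\langle\cdot\rangle$. Put
\[\mathcal E=\frac{\langle H\rangle-E_0}N,\qquad e_i=-\frac1{dN}\sum_{\langle xy\rangle}\langle S^i_xS^i_y\rangle,\qquad u=e_3+\frac{\mathcal E}{d(\Delta-1)} .\]
Rotating $\psi$ so as to exchange axes $i$ and $3$ gives a vector of energy at least $E_0$. Hence $e_1,e_2\le u$. The N\'eel vector gives $E_0\le-dN\Delta S^2$, so $e_1+e_2+\Delta e_3\ge\Delta S^2-\mathcal E/d$. It follows that $u\ge u_0$.

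Let $\delta,t>0$ and $w=\varphi_+1_{\{|k|>\delta\}}$. Let $a,a'\ge0$ vanish where $w$ does. Elsewhere determine them by
\[aa'=w,\qquad \frac{du}2\,a^2(1+\varphi)=\frac{a'^2}{2\Delta\ell}.\]
The two sides of the last equation then add up to
\[J=w\sqrt{\frac u{2\Delta}}\sqrt{\frac{1+\varphi}{1-\varphi}} .\]
For $\eta\in\bR^\Lambda$ define the diagonal operator
\[K_\eta=(2\pi)^{-N/4}\exp\bigl(-\tfrac14|\eta-\sqrt t\,as|^2\bigr),\qquad\int K_\eta^2\,d\eta=1 .\]
Apply Theorem \ref{GD} to the vector $K_\eta\psi$ with $f=\sqrt t\,a'\eta$, and integrate over $\eta$.

Let $H^\perp$ be the off-diagonal part of $H$. Its term on the edge $xy$ changes $s$ by $\pm1_{\{x,y\}}$. Hence $\int K_\eta HK_\eta\,d\eta=H-(1-e^{-t\zeta})H^\perp$, where, by cubic symmetry,
\[\zeta=\tfrac18\bigl|a1_{\{x,y\}}\bigr|^2=\frac1{4N}\sum_ka^2(1+\varphi).\]
Also $-\langle H^\perp\rangle=dN(e_1+e_2)\le2dNu$. On the other side of the inequality, $\eta$ is Gaussian with mean $\sqrt t\,as$ and unit covariance when $s$ is given. We get
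\[N\mathcal E+2dNut\zeta\ \ge\ t\langle(s,ws)\rangle-\frac t{2\Delta}\sum_k\frac{a'^2}\ell-\frac{t^2}{2\Delta}\langle(s,w^2\ell^{-1}s)\rangle .\]
As $|s|^2\le S^2N$, this gives
\begin{equation}\label{IR}
\frac1N\langle(s,ws)\rangle\le\frac1N\sum_kJ+\frac{\mathcal E}t+\frac{Ct}{\delta^2}.
\end{equation}

Choose $I>I_d$ with $u_0-I\sqrt{u_0/(2\Delta)}=5m^2$. Since $u\ge u_0$, we have $u-I\sqrt{u/(2\Delta)}\ge5m^2$. For $L$ large, depending only on $\delta$ and the model, the Riemann sum in (\ref{IR}) is at most $I\sqrt{u/(2\Delta)}$. Let $P=1_{\{|k|\le\delta\}}$. Then $\varphi\le P+w$ and $Ne_3=\langle(s,\varphi s)\rangle$. Therefore
\[\frac1N\langle|Ps|^2\rangle\ge5m^2-\frac{\mathcal E}{d(\Delta-1)}-\frac{\mathcal E}t-\frac{Ct}{\delta^2}.\]

Finally, let $\Pi$ be the projection onto the functions that are constant on each cube. The Poincar\'e inequality in a cube gives $\|(1-\Pi)P\|\le\rho\delta$. So, if $\rho\delta\le1$,
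\[|Ps|^2\le(|\Pi s|+\rho\delta|s|)^2\le\rho^d\sum_bM_b^2+3\rho\delta S^2N .\]
Take $\delta=m^2/(3S^2\rho)$ and $t=m^2\delta^2/C$. The result is
\[N^{-1}\rho^d\sum_b\langle M_b^2\rangle\ge3m^2-C'\rho^2\mathcal E,\]
which is (\ref{order}).\eop

\section{The Chessboard Estimate}\label{Schess}

Tile the space-time torus $\Lambda\times\bR/\beta\bZ$ by a grid of $\nu$ congruent boxes, called cells, with an even number in each direction. Let $\mathcal A$ be an event that depends on $\tau$ in one cell. Transport it to every cell by successive reflections in the faces, and let $\mathcal A^*$ be the intersection of all these copies. By Lemma \ref{props}(1) we may use the following theorem of \cite{FL,FILS}.

\begin{Thm}[Chessboard Estimate]\label{chess}
If $\mathcal A_1,\dots,\mathcal A_k$ belong to distinct cells, then $\bP(\bigcap_i\mathcal A_i)\le\prod_i\bP(\mathcal A_i^*)^{1/\nu}$.
\end{Thm}

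An even integer $r$, a number $t_0>0$ and an integer $n$ will be chosen later, in this order. Put $R=4^nr$. We always take $L$ and $\beta$ to be multiples of $R$, with $L$ large in terms of $R$, and then $\beta$ large.

For $0\le j\le n$, the \emph{$j$-blocks} are the cubes $B=b\times I$ of the grid of mesh $4^jr$ in space-time. Two blocks \emph{touch} if they share at least a corner. Let $\hat B$ be the union of the $3^D$ $j$-blocks that touch $B$, itself included. Let $M_B$ be the average of $M_b(t)$ over $t\in I$. It is an odd, increasing function of $\tau$. A point $(u,t)$ belongs to the block that contains its site and time.

\begin{Def}{\rm A $0$-block $b\times I$ is \emph{good} if the two endpoints of $I$, together with the times of all bars that have an end in the block, are at mutual distance at least $t_0$. For $j\ge1$, a $j$-block $B$ is \emph{good} if the numbers $M_{B'}$, for the $(j-1)$-blocks $B'\subset\hat B$, are all positive or all negative. Their sign is then denoted by $\sigma(B)$. Blocks that are not good are \emph{bad}.}
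\end{Def}

For a good block with $j\ge1$ we have $\sigma(B)=\sgn M_B$. Touching good blocks have the same $\sigma$.

\begin{Prop}\label{bad}
Given $\kappa>0$, one can choose $r$ and $t_0$, independently of $n$, so that for $0\le j\le n$ any $k$ distinct $j$-blocks are all bad with probability at most $\exp(-\kappa4^jk)$.
\end{Prop}

\pf Let $j\ge1$ and $\rho=4^{j-1}r$. We use three kinds of events, in cells made of $(j-1)$-blocks:
\begin{enumerate}
\item[A1)] in a block $b\times I$, the event $\int_IM_b(t)^2\,dt\le2m^2\rho$;
\item[A2)] in two blocks $B,B'$ adjacent in a space direction, the event $M_B-M_{B'}\ge m$;
\item[A3)] in the union $b\times I'$ of two blocks adjacent in time, and for fixed $t,t'\in I'$, the event $M_b(t)-M_b(t')\ge m/4$.
\end{enumerate}
We claim that each of them satisfies
\begin{equation}\label{star}
\bP(\mathcal A^*)\le\dim\mathbf H\cdot\exp(-c\beta N/\rho^2).
\end{equation}

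For (A1), let $W$ be the right side of (\ref{order}). On $\mathcal A^*$ we have $\int W\,dt\ge cm^2\beta N/\rho^2$. Now use (\ref{FK}) and Markov's inequality.

For (A2), $\mathcal A^*$ implies $\int(\chi,s)\,dt\ge m\beta N/2$. Here $\chi=\pm1$ is a square wave of period $4\rho$ in one coordinate. It is the discrete derivative of a function bounded by $\rho$, so $(\chi,\ell^{-1}\chi)\le\rho^2N$. By Theorem \ref{GD} we may use (\ref{FK}) with $W=\mu(\chi,s)-\mu^2\rho^2N/2$. Take $\mu=m/(2\rho^2)$.

For (A3), put $\mathcal M=\sum_xs_x$. On $\mathcal A^*$, each of the $\beta/(2\rho)$ time layers contains prescribed times $t_i,t_i'$ with $\mathcal M(t_i)-\mathcal M(t_i')\ge mN/4$. Consider
\[\Tr e^{-\beta H}\cdot\bE\exp\Bigl(\mu\sum_i\bigl(\mathcal M(t_i)-\mathcal M(t_i')\bigr)\Bigr).\]
This is the trace of a product of semigroups, of total duration $\beta$, generated by $H$ and by $e^{\pm\mu\mathcal M}He^{\mp\mu\mathcal M}$. For $0\le\mu\le1$ the latter operators have hermitian part
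\[H+(\cosh2\mu-1)H^\perp\ge E_0-C\mu^2N .\]
So the expectation is at most $\dim\mathbf H\cdot e^{C\mu^2\beta N}$. Markov's inequality, with $\mu$ a small multiple of $1/\rho$, finishes the proof of (\ref{star}).

For large $\beta$ the factor $\dim\mathbf H$ is absorbed by decreasing $c$. As $\nu\le\beta N/\rho^D$, we get
\begin{equation}\label{z}
\bP(\mathcal A^*)^{1/\nu}\le\exp(-c\rho^{d-1})\le e^{-c\rho}.
\end{equation}
This is where we need $d\ge2$.

Let (A3$'$) be the event $\iint_{I'\times I'}(M_b(t)-M_b(t'))^2\,dt\,dt'\ge m^2\rho^2$. Since $|M_b|\le S$, its indicator is at most $C$ times the average over $t,t'$ of the indicator of (A3). Suppose that none of (A1), (A2), (A3$'$) occurs inside $\hat B$. In each $(j-1)$-block $B'\subset\hat B$, the function $M_b(t)$ then has mean square above $2m^2$ and variance below $m^2$. So $|M_{B'}|>m$. The values of $M$ on blocks sharing a face differ by less than $m$. Hence $B$ is good.

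Among $k$ given $j$-blocks, at least $k/5^D$ have disjoint sets $\hat B$. If they are bad, each of these sets contains a cell in which (A1), (A2) or (A3$'$) occurs. There are at most $C^k$ ways to choose the cells and events. Every cell belongs to one of $2D+1$ grids, and we keep the grid that occurs most often. By Theorem \ref{chess}, (\ref{z}), and Fubini's theorem in the case of (A3$'$), the probability is at most
\[C^k\bigl(Ce^{-c\rho}\bigr)^{k/(5^D(2D+1))}.\]
This is below $\exp(-\kappa4^jk)$ for all $j\ge1$ once $r$ is large.

Now let $j=0$. Select at least $k/3^D$ of the blocks so that no two touch. No bar has ends in two of them. In a bad block there is a bar within time $t_0$ of the bottom or top, or there are two bars within time $t_0$ of each other. By Lemma \ref{props}(2), the probability is at most $(C_rt_0)^{k/3^D}$ for small $t_0$, where $C_r$ does not depend on $t_0$. Choose $t_0$ accordingly.\eop

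We fix $\kappa=8(1+\log2+2D\log12)$, and with it $r$ and $t_0$.

\section{Loops of the Minority Colour}\label{Sloops}

The next lemma fails for $\lambda=0$, because all the points in it may lie on a single loop. Its proof sets aside a small part of the marks, as in the sprinkling method of percolation theory \cite{ACCFR}.

\begin{Lemma}\label{lock}
There is $\alpha>0$, independent of $n$, $L$ and $\beta$, with the following property. Condition on the bars. Let $A$ be a set of good $0$-blocks, and fix a point $z_B$ in each $B\in A$. Let $\mathcal G$ be the event that $M_B>0$ for at least three quarters of the $B\in A$. Then
\[\bP\bigl(\mathcal G,\ \tau(z_B)=-1\text{ for all }B\in A\ \big|\ \text{\rm bars}\bigr)\le2e^{-\alpha|A|}.\]
\end{Lemma}

\pf The bars cut the time interval of a good $0$-block $B$ into at most $r/t_0$ pieces, each of length at least $t_0$. So at most $K=2Sr^D/t_0$ loops meet $B$. Suppose that each edge inside $B$ carries a mark in each piece. These marks connect all the loops that meet $B$, since the graph above the cube is connected, and a bar cuts only two of its at least four time lines. The Poisson probability of this event is at least some $p\in(0,1)$ that depends only on $d,S,\lambda,r,t_0$.

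The Poisson law of the marks inside $B$ is therefore $p\mu_1+(1-p)\mu_0$, with probability measures $\mu_0,\mu_1$, where $\mu_1$ is carried by that event. Let $1_B(\tau)$ indicate that $\tau$ is constant on $B$. Such a $\tau$ is compatible with all marks inside $B$. So the Poisson probability that these marks are compatible with $\tau$ equals
\[\mu_0(\text{marks compatible with }\tau)\cdot\bigl(1-p+p1_B(\tau)\bigr).\]
Consequently the law of $\tau$, given the bars, is a mixture of probability measures proportional to
\begin{equation}\label{mix}
\pi(\tau)\prod_{B\in A}\bigl(1-p+p1_B(\tau)\bigr).
\end{equation}
Here $\pi$ gives independent uniform signs to the classes of some partition of the loops. It is enough to prove the bound for (\ref{mix}).

For $F\subset A$, let $\mathcal C_F$ be the event that $\tau$ is constant on each block of $F$. Let $\mathcal N_F\subset\mathcal C_F$ be the event that $\tau=-1$ on all of them. Expanding the product writes the measure (\ref{mix}) as $\sum_Fq(F)\,\pi(\,\cdot\mid\mathcal C_F)$, where $q$ is a probability measure and
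\[q(F)\propto\Bigl(\frac p{1-p}\Bigr)^{|F|}\pi(\mathcal C_F).\]
On $\mathcal C_F$, the conditions $\tau(z_B)=-1$ imply $\mathcal N_F$. So the probability in question is at most
\[\sum_Fq(F)\,\Phi(F),\qquad\Phi(F)=\pi(\mathcal G\mid\mathcal N_F).\]

Since $\pi$ is a product measure and $\mathcal G$ is increasing, $\Phi$ decreases with $F$. Also $\pi(\mathcal C_{F\cup\{B\}})\ge2^{-K}\pi(\mathcal C_F)$. Under $q$, each block therefore belongs to $F$ with conditional probability at least $p'=2^{-K}p$, whatever the status of the others. So we may replace $q$ by the Bernoulli law $q'$ of density $p'$.

The event $\mathcal D_F=\{\sum_{B\in F}\sgn M_B\le0\}$ depends only on the classes that meet the blocks of $F$. By symmetry, $\pi(\mathcal D_F)\ge\frac12$. Of all colourings of these classes, $\mathcal N_F$ is the least favourable to $\mathcal G$. Thus
\[\Phi(F)\le\pi(\mathcal G\mid\mathcal D_F)\le2\pi(\mathcal G\cap\mathcal D_F).\]
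Finally, for fixed $\tau\in\mathcal G$,
\[q'\{F:\tau\in\mathcal D_F\}\le\prod_{B\in A}\bigl(1-p'+p'2^{-\sgn M_B}\bigr)\le\exp\bigl(-\tfrac38p'|A|+\tfrac14p'|A|\bigr).\]
The lemma follows with $\alpha=p'/8$.\eop

\begin{Def}{\rm A loop \emph{escapes} from a block $B$ if it meets $B$ and is not contained in $\hat B$. An $n$-block $B$ is \emph{defective} if it is bad, or if it is good and a loop of colour $-\sigma(B)$ escapes from it.}
\end{Def}

To select the set $A$ along a loop we use embedded binary trees, as in \cite{Sz,Ra}. A \emph{tree} has an $n$-block as its root. Each of its $j$-blocks $B$ with $j\ge1$ has two children. These are $(j-1)$-blocks $B',B''$ such that $\hat B'$ and $\hat B''$ are disjoint subsets of $\hat B$. Thus a tree has $2^{n-j}$ distinct $j$-blocks, and its $0$-blocks are called leaves. The number of trees with a given root lies between $1$ and $12^{2D2^n}$.

\begin{Lemma}\label{tree}
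If a loop escapes from an $n$-block, then it meets every leaf of some tree with that root.
\end{Lemma}

\pf Let the loop escape from a $j$-block $B$, $j\ge1$. Measure distance from $B$ in the maximum norm on the grid of $(j-1)$-blocks. Then $\hat B$ consists of the blocks at distance at most $4$. The loop meets a block $B'$ at distance $0$ and a block $B''$ at distance $3$. These are admissible children, and the loop escapes from both. Now iterate.\eop

\begin{Prop}\label{defect}
Given $\vartheta>0$, one can choose $n$ so that any $k$ distinct $n$-blocks are all defective with probability at most $\vartheta^k$.
\end{Prop}

\pf Call a tree \emph{spoiled at level $j$} if more than $2^{n-2j-3}$ of its $j$-blocks are bad. An $n$-block is of \emph{type $j$}, $0\le j\le n$, if it is the root of such a tree. A bad $n$-block is of type $n$. A defective block of none of these types is therefore good, and we call it of \emph{type $\pm$} according to its sign $\sigma$. We first estimate the probability that $k$ given $n$-blocks, with disjoint sets $\hat B$, are all of one given type.

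For type $j$, sum over the trees and over the sets of their bad $j$-blocks. Proposition \ref{bad} and the choice of $\kappa$ give the bound
\[\bigl(12^{2D2^n}\,2^{2^n}e^{-\kappa2^n/8}\bigr)^k=e^{-2^nk}.\]

For type $+$, note two properties of a tree that is not spoiled and whose root has $\sigma=+1$. First, at least $\frac782^n$ of its leaves are good. Second, at most $\sum_{j\ge1}2^j\,2^{n-2j-3}\le\frac182^n$ of its leaves have a bad proper ancestor. Every other leaf has $M_B>0$, because a good block passes its sign to its children.

Now condition on the bars. For each given root and each loop that escapes from it, fix a tree as in Lemma \ref{tree}, and a point of the loop in each leaf. Call the loop \emph{eligible} for that root if the tree has at least $\frac782^n$ good leaves. All of this depends on the bars alone. An eligible loop meets a good $0$-block in $\hat B$, so each root has at most $K(3\cdot4^n)^D$ eligible loops.

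If all $k$ roots are of type $+$, each has an eligible loop of colour $-1$. Let $A$ consist of the good leaves of the $k$ corresponding trees. Then $|A|\ge\frac782^nk$, and at most $\frac182^nk\le\frac14|A|$ blocks of $A$ have $M_B\le0$. Sum Lemma \ref{lock} over the choices of eligible loops. The probability is at most
\[\Bigl(2K(3\cdot4^n)^D\exp\bigl(-\tfrac78\alpha2^n\bigr)\Bigr)^k .\]
Type $-$ is symmetric to type $+$.

For large $n$, all these bounds are at most $\exp(-\alpha'2^nk)$, where $\alpha'=\min(1,\alpha/2)$. Among any $k$ defective blocks, at least $k/(5^D(n+3))$ have disjoint sets $\hat B$ and a common type. So the probability in the proposition is at most
\[(n+3)\,2^k\exp\Bigl(-\frac{\alpha'2^nk}{5^D(n+3)}\Bigr).\]
For large $n$ this is below $\vartheta^k$ for every $k\ge1$.\eop

\section{The Spin Gap}\label{Sgap}

Fix $n$ by Proposition \ref{defect} with $\vartheta=\frac12e^{-2}7^{-D}$. In this section all blocks are $n$-blocks. Link two blocks if their distance in the grid is at most $3$ in the maximum norm. For a linked component $\Gamma$ of the set of defective blocks, put $\hat\Gamma=\bigcup_{B\in\Gamma}\hat B$. The sets $\hat\Gamma$ of different components do not touch. Let $\mathcal U$ be the union of those components $\Gamma$ for which $\hat\Gamma$ meets every time layer, and let $|\mathcal U|$ be the number of its blocks.

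\begin{Lemma}\label{charge}
Almost surely, $\beta|Q|\le2S(3R)^D|\mathcal U|$.
\end{Lemma}

\pf Let $\sigma(u,t)=\sigma(B)$ if $(u,t)$ lies in a block $B$ that is not defective, and $\sigma(u,t)=0$ otherwise. Let $Z$ be the union of the loops that meet a defective block. Define
\[G(u,t)=\varepsilon_u\bigl(\tau(u,t)-\sigma(u,t)\bigr)1_Z(u,t).\]
We consider times $t$ at which there is no bar and no boundary between time layers. We claim that
\begin{equation}\label{sumG}
2Q=\sum_uG(u,t).
\end{equation}
Since $R$ is even, $\varepsilon$ sums to zero over the cube of any block. Hence $2Q=\sum_u\varepsilon_u(\tau-\sigma)(u,t)$. Let $\gamma$ be a loop outside $Z$. Both $\tau$ and $\sigma$ are constant on it. The sum of $\varepsilon_u$ over the points $(u,t)\in\gamma$ does not depend on $t$, because the two ends of a bar have opposite parity. If $\tau\ne\sigma$ on $\gamma$, then $\gamma$ is contained in some $\hat B$. It then misses some times, and that sum is zero. So $\gamma$ contributes nothing, which proves (\ref{sumG}).

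Suppose $G\ne0$ at a point of a block $B$ that is not defective. The loop through this point has colour $-\sigma(B)$, so it stays in $\hat B$. It also meets a defective block. Hence $G$ is supported in the union of the sets $\hat\Gamma$. Let $Q_\Gamma(t)$ be the part of the sum (\ref{sumG}) that comes from $\hat\Gamma$. We show that it is constant in $t$. There are two kinds of times at which it could change.

At a bar on $uv$, both just before and just after it,
\[G(u,t)+G(v,t)=\varepsilon_u\bigl(\sigma(v,t)-\sigma(u,t)\bigr)1_Z(u,t).\]
If the two values of $\sigma$ differ, one of the two blocks is defective, and $1_Z=1$ before and after. So this sum is unchanged in every case.

At a boundary between time layers, fix a spatial cube. If $\sigma$ does not change over this cube, then neither does $G$. If it changes, one of the two blocks is defective, so $1_Z=1$ over the whole cube at that time. The sum of $G$ over the cube then changes by a multiple of $\sum\varepsilon_u=0$.

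In both situations the points involved lie in touching blocks. So those with $G\neq0$ belong to a single $\hat\Gamma$, and $Q_\Gamma$ is indeed constant. It vanishes unless $\hat\Gamma$ meets every time layer. Integration over $t$ gives $\beta|Q_\Gamma|\le2\cdot2S(3R)^D|\Gamma|$. Now sum over $\Gamma\subset\mathcal U$.\eop

\begin{Thm}[Spin Gap]\label{main}
Let $d\ge2$ and $\Delta>1$, and assume {\rm(\ref{cond})}, which is automatic unless $(d,S)=(2,\frac12)$. Then there are $h_0>0$ and an even integer $L_0$ such that the spin-$S$ Hamiltonian {\rm(\ref{H})} satisfies
\[H-E_0\ge h_0|Q|\]
whenever $L$ is a multiple of $L_0$.
\end{Thm}

\pf Put $h_0=1/(2S(3R)^D)$, and let $L_0$ be a sufficiently large multiple of $R$. Let $O$ be the set of blocks in three consecutive time layers. Its size $3(L/R)^d$ does not depend on $\beta$, and every component of $\mathcal U$ meets $O$. The graph of links has degree less than $7^D$. So a given block lies in at most $(e7^D)^k$ connected sets of size $k$. Sum over the possible values of $\mathcal U$, using Lemma \ref{charge} and Proposition \ref{defect}:
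\[\frac{\Tr e^{-\beta(H-h_0|Q|)}}{\Tr e^{-\beta H}}=\bE\,e^{\beta h_0|Q|}\le\bE\,e^{|\mathcal U|}\le\Bigl(\sum_{k\ge0}(e^27^D\vartheta)^k\Bigr)^{|O|}=2^{|O|}.\]
Let $\beta\to\infty$ through multiples of $R$, with $L$ fixed. The lowest eigenvalue of $H-h_0|Q|$ must be at least $E_0$. Lemma \ref{split} completes the proof.\eop

\begin{Cor}\label{cor}
Under the assumptions of the theorem, and for $L$ a multiple of $L_0$, the following hold:
\begin{enumerate}
\item[\rm1)] For $|h|<h_0$, the ground states of $H-hQ$ are those of $H$, and they have $Q=0$. Thus the infinite-volume ground-state energy per site is constant for $|h|\le h_0$.
\item[\rm2)] Every ground state satisfies $|\langle S^+_xS^-_y\rangle|\le Ce^{-c|x-y|}$, where $|x-y|$ is the distance on the torus.
\end{enumerate}
\end{Cor}

\pf (1) is immediate.

(2) We follow \cite{HK,NS}, using the gap only in the sectors $Q=\pm1$. Let $x\ne y$, and write the real-time commutator as
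\[\bigl\langle[e^{itH}S^+_xe^{-itH},S^-_y]\bigr\rangle=\int e^{-itE}\,d\mu(E).\]
The complex measure $\mu$ has total variation at most $C$. It is supported in $|E|\ge h_0$, and $\int\sgn E\,d\mu=2\langle S^+_xS^-_y\rangle$. On this support $\sgn E$ differs by at most $e^{-T^2h_0^2}$ from
\[\operatorname{erf}(TE)=\frac1\pi\int_\bR\frac{\sin tE}t\,e^{-t^2/(4T^2)}\,dt .\]
By the Lieb--Robinson bound \cite{NS}, the commutator has norm at most $C|t|e^{v|t|-|x-y|}$, with $v$ independent of $L$. So
\[|\langle S^+_xS^-_y\rangle|\le Ce^{-T^2h_0^2}+CTe^{v^2T^2-|x-y|}.\]
Take $T^2=|x-y|/(2v^2)$.\eop

\begin{Rem}{\rm Condition (\ref{cond}) entered only through Lemma \ref{basic}. To settle the remaining values of $\Delta$ for $d=2$, $S=\frac12$, it would suffice to prove that lemma there with some $m>0$. Our $h_0$ is far smaller than the spin-wave value $2dS\sqrt{\Delta^2-1}$. We make no assertion about excitations inside the sector $Q=0$.}
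\end{Rem}

\section{The Hard-Core Bose Gas}

Consider hard-core bosons on $\Lambda$, with hopping $J>0$ and nearest-neighbour repulsion $U\ge0$:
\[H_{\rm B}=\sum_{\langle xy\rangle}\Bigl(-J(a_x^*a_y+a_y^*a_x)+U\bigl(n_x-\tfrac12\bigr)\bigl(n_y-\tfrac12\bigr)\Bigr).\]
Let $E_{\rm B}(M)$ be the lowest energy with $M$ particles. Under $a_x=\varepsilon_xS^-_x$, the operator $H_{\rm B}$ becomes $2JH$, with $S=\frac12$ and $\Delta=U/(2J)$, and $Q$ becomes $M-N/2$ \cite{MM}. For $d\ge3$ and $0\le U\le2J$, the half-filled ground state is known to have Bose--Einstein condensation \cite{KLS1,KLS2,KK}. We can now describe the other side of $U=2J$.

\begin{Cor}
Let $d\ge3$ and $U>2J$. There are $h_0>0$ and $L_0$ such that, for all multiples $L$ of $L_0$ and all $M$,
\[E_{\rm B}(M)\ge E_{\rm B}(N/2)+2Jh_0\,|M-N/2| .\]
The one-body density matrix $\langle a_x^*a_y\rangle$ of the half-filled ground state decays exponentially, uniformly in $L$. So the gas is incompressible and has no condensate, and the transition takes place exactly at $U=2J$.
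\end{Cor}

\pf Apply Theorem \ref{main} and Corollary \ref{cor}. The exponential decay bounds the largest eigenvalue of the density matrix uniformly in $L$.\eop

\end{document}
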